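\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\OT}{\mathrm{OT}}
\newcommand{\mat}{\operatorname{mat}}
\newcommand{\agr}{\operatorname{agr}}

\title{Interactive communication complexity of the earth mover's distance
on the Hamming cube, with application to sublinear algorithms}
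\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The earth mover's distance (EMD) is a standard way to compare distributions, and many algorithms try to approximate it without reading or storing their input in full. Its communication complexity limits such algorithms but is poorly understood. On $\{0,1\}^d$, the known lower bound for a constant-factor approximation is $\Omega(d)$ bits, which leaves open whether polynomially many bits suffice. We show that, for every $\alpha<3$, an $\alpha$-approximation requires $2^{\Omega(\sqrt d)}$ bits, even with public randomness and any number of rounds. The same bound holds for an additive error proportional to $d$. For a suitable $\{0,1\}$-valued cost on $n$ points, we show that distinguishing transport cost $0$ from transport cost at least $1-\delta$ requires $2^{\Omega(\sqrt{\log n})}$ bits. As an application, we obtain lower bounds for conditional sampling, multi-pass streaming and entropic optimal transport.
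\end{abstract}

\section{Introduction}

Optimal transport is used to compare images \cite{RTG}, documents \cite{KSKW} and other data that are naturally represented as distributions. Given probability measures $\mu,\nu$ on finite sets $\cA,\cB$ and a cost $c:\cA\times\cB\to[0,\infty)$, the optimal transport cost is
\begin{equation}\label{eq:OT}
\OT_c(\mu,\nu):=\min_{\pi\in\Pi(\mu,\nu)}\sum_{a,a'}c(a,a')\,\pi(a,a'),
\end{equation}
where $\Pi(\mu,\nu)$ is the set of couplings. When $c$ is a metric, \eqref{eq:OT} is the earth mover's distance $W_1(\mu,\nu)$. The basic high-dimensional example is the cube $\{0,1\}^d$ with the Hamming distance $\rho$.

Suppose that the cost is public, Alice holds $\mu$, and Bob holds $\nu$. How many bits must they exchange to approximate \eqref{eq:OT}? A lower bound in this model applies at once to sketches, to streaming algorithms with any number of passes, and to algorithms that access the two measures through separate oracles.

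For the discrete metric, \eqref{eq:OT} is the total variation distance, and short sketches estimate it accurately \cite{Indyk06}. For the cube, Andoni, Indyk and Krauthgamer \cite{AIK} proved that an $\alpha$-approximation requires $\Omega(d/\alpha)$ bits. A recent account of geometric streaming \cite{PSW} still records this as the known lower bound. It does not exclude a $1.01$-approximation using about as many bits as it takes to name a single point. On the other side, protocols with $\mathrm{poly}(d)$ bits are known for approximation factors that grow with $d$ \cite{Charikar,AIK,CJLW}.

In this work we ask whether $\mathrm{poly}(d)$ bits suffice for an accurate approximation, and we prove that they do not. \emph{Every approximation factor below $3$ requires $2^{\Omega(\sqrt d)}$ bits.}

There are two obstacles to such a bound. First, the transport cost is Lipschitz in total variation, so no single point matters. In the instances of \cite{AIK}, Alice can send one random point and Bob can check whether it has a close partner. A hard instance must hide the partners of most points among many useless neighbors. Second, a point carries only $d$ bits and cannot store a long list of neighbors. The neighbors must therefore come from a public graph, and yet their usefulness must remain unpredictable after a long conversation. We construct a point--line incidence graph with this property and then realize it inside the cube.

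\subsection{Contributions}

\begin{itemize}
\item We prove that approximating $W_1$ on $\{0,1\}^d$ within any constant factor $\alpha<3$ requires $2^{\Omega(\sqrt d)}$ bits of interactive communication (Theorem~\ref{thm:cube} and Corollary~\ref{cor:approx}). The hard instances have distance of order $d$, so the bound also holds for additive error $\kappa d$ with a small constant $\kappa>0$.

\item For costs with values in $[0,1]$, answering $1/2$ gives additive error $1/2$ with no communication. We show that every smaller constant error requires $2^{\Omega(\sqrt{\log n})}$ bits for some cost on $n$ points (Theorem~\ref{thm:cost}).

\item We derive lower bounds for conditional sampling and for multi-pass streams (Corollary~\ref{cor:oracle}). We also show that the communication needed for entropic transport is superpolynomial in the inverse regularization parameter (Corollary~\ref{cor:entropic}).

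\item The proof has two ingredients that can be used separately. One is a fixed graph whose induced subgraphs have matching numbers that are hard to estimate by adaptive vertex queries (Proposition~\ref{prop:query}). The other turns any relation defined by $D$ bilinear products into transport on a cube of dimension $O(D)$, with a gap approaching $3$ (Lemma~\ref{lem:encode}).
\end{itemize}

Table~\ref{tab:results} lists the resulting bounds.

\begin{table}[ht]
\centering
\caption{Lower bounds on interactive communication}
\label{tab:results}
\smallskip
\small
\begin{tabular}{@{}llll@{}}
\toprule
Cost & Accuracy & Bits & Reference\\
\midrule
Hamming distance on $\{0,1\}^d$ & factor $\alpha$ & $\Omega(d/\alpha)$ & \cite{AIK}\\
Hamming distance on $\{0,1\}^d$ & constant factor $\alpha<3$ & $2^{\Omega(\sqrt d)}$ & Corollary~\ref{cor:approx}\\
Hamming distance on $\{0,1\}^d$ & additive $\kappa d$ & $2^{\Omega(\sqrt d)}$ & Corollary~\ref{cor:approx}\\
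Euclidean distance on $\{0,1\}^d$ & constant factor $\alpha<\sqrt3$ & $2^{\Omega(\sqrt d)}$ & Corollary~\ref{cor:approx}\\
A $\{0,1\}$-valued cost on $n$ points & additive constant $<1/2$ & $2^{\Omega(\sqrt{\log n})}$ & Theorem~\ref{thm:cost}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Related work}

Khot and Naor \cite{KN} used cosets of linear codes to show that EMD on the cube needs distortion $\Omega(d)$ to embed into $L_1$. The communication bound of \cite{AIK} builds on their construction and is the closest earlier result. Distortion bounds for high-dimensional grids appear in \cite{GORY}. Chen, Jayaram, Levi and Waingarten \cite{CJLW} gave a two-pass $\widetilde O(\log n)$-approximation for $n$-point sets in polylogarithmic space, and they point out that tight bounds for sketching and streaming EMD remain open. In the plane, sketches of polynomial size are given in \cite{ADIW}, and constant-factor sketches of constant size are ruled out in \cite{AKR}. Rohatgi \cite{Rohatgi} proved conditional lower bounds on running time.

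Our proof borrows several ideas. Hiding a matching among useless neighbors goes back to Parnas and Ron \cite{PR}. Graphs with many induced matchings of linear size were constructed by Fischer et al.\ \cite{FLNRRS}. Our directions form a design in the sense of Nisan and Wigderson \cite{NW}, with the averaged intersection condition of Raz, Reingold and Vadhan \cite{RRV}. Our active points form a random DNF similar to Talagrand's \cite{Talagrand}, a familiar tool in monotonicity testing \cite{BB,PRW}. We pass from queries to communication by the lifting theorem of Chattopadhyay, Filmus, Koroth, Meir and Pitassi \cite{CFKMP}, which follows the randomized lifting theorem of \cite{GPW}. Algebraic geometry codes were used to create gaps in Hamming distance by Rubinstein \cite{Rubinstein}, within the framework of \cite{ARW}. Masking a product of codewords by a random codeword is standard in secure computation \cite{CC}. Finally, we use uniform measures on cosets as in \cite{KN}.

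\subsection{Notations}

We write $[n]=\{1,\dots,n\}$, and $\log$ is the binary logarithm. The symbol $\odot$ denotes the coordinatewise product, and $\langle\cdot,\cdot\rangle$ is the inner product over $\F_2$. The size of a maximum matching in a graph $G$ is $\mat(G)$. For $z\in\{0,1\}^{V(G)}$, the subgraph induced by $\{v:z_v=1\}$ is $G[z]$. For a relation $E\subseteq\cA\times\cB$, we write $\OT_E$ for \eqref{eq:OT} with the cost $1-\mathbf 1_E$. Thus $\OT_E(\mu,\nu)$ is the least mass that a coupling can put outside $E$. An $\alpha$-approximation of a number $W\ge0$ is a number in $[W,\alpha W]$.

\subsection{Organization}

Section~\ref{sec:background} states the published results that we use. Section~\ref{sec:geometry} describes the incidence graph and its query problem. The communication lower bounds are stated in Section~\ref{sec:main} and applied in Section~\ref{sec:application}. The proofs for Sections~\ref{sec:geometry} and~\ref{sec:main} are given in full in the Appendix.

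\section{Background and mathematical preliminaries}\label{sec:background}

\subsection{Communication and lifting}

All protocols may use public randomness and any number of rounds. Their cost is the worst-case number of bits exchanged, and they must be correct with probability at least $2/3$ on every admissible input. We write $R^{\rm cc}$ for the least cost of such a protocol. We write $R^{\rm dt}_\eta$ for the least worst-case number of adaptive queries made by a randomized decision tree with error at most $\eta$.

Let $F$ be a promise problem on $\{0,1\}^V$. In the problem $F\circ\mathrm{IP}_b$, Alice holds $(u_v)_{v\in V}$ and Bob holds $(w_v)_{v\in V}$, with $u_v,w_v\in\F_2^b$. They must solve $F$ on the string $z_v=\langle u_v,w_v\rangle$. The inner product has discrepancy at most $2^{-b/2}$, and a promise problem is a search problem in which both answers are allowed outside the promise. The main theorem of \cite{CFKMP} therefore gives the following.

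\begin{theorem}[Lifting, \cite{CFKMP}]\label{thm:lifting}
There is an absolute constant $C_0$ such that, whenever $b\ge C_0\log|V|$,
\[
R^{\rm cc}(F\circ\mathrm{IP}_b)=\Omega\big((R^{\rm dt}_{\eta}(F)-O(1))\,b\big),
\qquad \eta=\tfrac13+2^{-b/16},
\]
with absolute implied constants.
\end{theorem}

\subsection{Function fields}\label{sec:fields}

\begin{theorem}[Garcia and Stichtenoth, \cite{GS}]\label{thm:GS}
For every prime power $k$ and every $j\ge1$, there is an algebraic function field with full constant field $\F_{k^2}$, genus at most $k^j$, and at least $(k-1)k^j$ rational places.
\end{theorem}

Fix such a field, of genus $g$, and a rational place $P_\infty$. Let $\cL_m$ be the vector space of functions whose only pole is at $P_\infty$ and has order at most $m$. We use three standard facts \cite[Chapter~1]{Stichtenoth}.
\begin{enumerate}
\item[(F1)] $\dim\cL_m\le m+1$, and the product of two elements of $\cL_m$ lies in $\cL_{2m}$.
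\item[(F2)] A nonzero element of $\cL_m$ vanishes at no more than $m$ rational places.
\item[(F3)] If $m\ge D+2g-1$, evaluation at any $D$ distinct rational places other than $P_\infty$ maps $\cL_m$ onto $\F_{k^2}^D$. This follows from the Riemann--Roch theorem.
\end{enumerate}

\section{Incidence geometry}\label{sec:geometry}

This section introduces the graph behind all of our bounds. Fix an integer $s\ge256$ and put
\[
K:=2^s,\qquad M:=2^{s^2},\qquad \theta:=2^{-14}.
\]
For words $i,i'\in[s]^s$, let $\agr(i,i')$ be the number of positions at which they agree.

\begin{lemma}[Directions]\label{lem:design}
There is a set $I\subseteq[s]^s$ of size $K$ such that, for every $i\in I$,
\[
\max_{i'\in I\setminus\{i\}}\agr(i,i')\le s/2,
\qquad
\sum_{i'\in I\setminus\{i\}}2^{\agr(i,i')}\le22K .
\]
\end{lemma}

We fix such a set and call its elements \emph{directions}.

\begin{definition}[Points and lines]
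The \emph{points} are the matrices in $X:=\F_2^{s\times s}$. For $i\in I$, put
\[
U_i:=\{(j,i_j):j\in[s]\},\qquad \varphi_i(x):=(x_{j,i_j})_{j\in[s]}\in\F_2^s .
\]
A \emph{line in direction $i$} is the set of all points that agree with a given point outside $U_i$. Let $L$ be the set of all lines, let $V:=X\sqcup L$, and let $H$ be the bipartite incidence graph on $V$.
\end{definition}

There are $M/K$ lines in each direction, so $|X|=|L|=M$. Each point lies on exactly one line in each direction. If $\ell$ has direction $i$, then $\varphi_i$ maps $\ell$ bijectively onto $\F_2^s$, whereas $|\varphi_{i'}(\ell)|=2^{\agr(i,i')}$ for $i'\ne i$.

\begin{definition}[Cells and active vertices]
A \emph{cell in direction $i$} is a pair $(i,y)$ with $y\in\F_2^s$. For a point $x$ and a line $\ell$ in direction $i$, put
\[
\cC(x):=\{(i',\varphi_{i'}(x)):i'\in I\},\qquad
\cC(\ell):=\{(i',y):i'\in I\setminus\{i\},\ y\in\varphi_{i'}(\ell)\}.
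\]
Let $T$ be a set of \emph{marked} cells. A point $x$ is \emph{active} if $\cC(x)\cap T\ne\emptyset$. A line $\ell$ is \emph{active} if $\cC(\ell)\cap T=\emptyset$. We write $z(T)\in\{0,1\}^V$ for the indicator of the active vertices, and $J(T)$ for the set of directions that contain a marked cell.
\end{definition}

Lemma~\ref{lem:design} shows that, for every $v\in V$,
\begin{equation}\label{eq:cells}
|\cC(v)|\le22K,\qquad\text{and $\cC(v)$ has at most $\sqrt K$ cells in each direction.}
\end{equation}

\begin{lemma}[Matching number]\label{lem:stars}
For every $T$, the number $\mat(H[z(T)])$ equals the number of active lines with direction in $J(T)$.
\end{lemma}

The matching number thus counts marked directions, rather than marked cells. Placing the marks in pairs, two to a direction, roughly halves it. A query algorithm can find marks, but one mark says almost nothing about the position of the other in its direction. This leads to the following problem.

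\begin{definition}[The query problem]
In the problem $F_s$, the input is $z\in\{0,1\}^V$, and the task is to distinguish
\[
\text{YES: }\ \mat(H[z])\ge\tfrac32\theta M
\qquad\text{from}\qquad
\text{NO: }\ \mat(H[z])\le\tfrac54\theta M .
\]
\end{definition}

\begin{proposition}[Query complexity]\label{prop:query}
$R^{\rm dt}_{0.35}(F_s)\ge K^{1/4}/2$.
\end{proposition}

The two lemmas are proved in Appendix~\ref{app:geometry} and the proposition in Appendix~\ref{app:query}.

\section{Main results}\label{sec:main}

We first treat general bounded costs, keeping track of the algebraic form of the hard cost. That form is then used to move the instances into the cube.

\subsection{Bounded costs}

\begin{theorem}[Zero--one costs]\label{thm:cost}
There is an absolute constant $\kappa>0$ with the following property. For every $\delta\in(0,1)$ and all sufficiently large $n$, there is a cost $c:[n]\times[n]\to\{0,1\}$ for which distinguishing
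\[
\OT_c(\mu,\nu)=0\qquad\text{from}\qquad\OT_c(\mu,\nu)\ge1-\delta
\]
requires at least $2^{\kappa\sqrt{\log n/\log(2/\delta)}}$ bits of communication.
\end{theorem}

The theorem follows from a more precise statement.

\begin{definition}[Bilinear size]
A relation $E\subseteq\cA\times\cB$ has \emph{bilinear size at most $D$} if there are maps $f:\cA\to\F_2^D$ and $h:\cB\to\F_2^D$, and a matrix $\Lambda$ over $\F_2$ with $D$ columns, such that
\[
(a,a')\in E\iff\Lambda\big(f(a)\odot h(a')\big)=0 .
\]
\end{definition}

Equivalently, $E$ is defined by a system of equations over $\F_2$. Each equation sets a sum of products to zero, each product multiplies a function of $a$ by a function of $a'$, and at most $D$ products occur in all.

\begin{proposition}[Hard bilinear relations]\label{prop:gap}
There are absolute constants $C_1\geq 1$ and $s_0$ with the following property. Let $\delta\in(0,1)$, $s\ge s_0$ and $D:=\lceil C_1s^2\log(2/\delta)\rceil$. There are sets $\cA,\cB$ of size at most $2^D$ and a relation $E\subseteq\cA\times\cB$ of bilinear size at most $D$ such that distinguishing
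\[
\OT_E(\mu,\nu)=0\qquad\text{from}\qquad\OT_E(\mu,\nu)\ge1-\delta
\]
requires at least $2^{s/4}$ bits. This holds even if $\mu$ and $\nu$ are uniform on sets of one prescribed size.
\end{proposition}

Both statements are proved in Appendix~\ref{app:transport}.

\subsection{The Hamming cube}

\begin{theorem}[EMD on the cube]\label{thm:cube}
For every $\delta\in(0,1)$ there is $\kappa>0$ such that the following holds for all sufficiently large $d$, with suitable integers $r\ge\kappa d$ and $n\le2^d$. Alice and Bob hold the empirical measures $\mu,\nu$ of two $n$-point multisets in $\{0,1\}^d$. They need at least $2^{\kappa\sqrt d}$ bits of communication to distinguish between these two cases.
\begin{enumerate}
\item[(i)] Some coupling $(\xi,\xi')$ of $\mu$ and $\nu$ has $\rho(\xi,\xi')=r$ almost surely.
\item[(ii)] Every coupling of $\mu$ and $\nu$ has $\rho(\xi,\xi')\ge(3-\delta)r$ with probability at least $1-\delta$.
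\end{enumerate}
\end{theorem}

\begin{corollary}[Approximation]\label{cor:approx}
Each of the following tasks on $\{0,1\}^d$ requires $2^{\Omega(\sqrt d)}$ bits of communication, even for multisets of at most $2^d$ points.
\begin{enumerate}
\item[(a)] Computing an $\alpha$-approximation of $W_1$, for a fixed $\alpha<3$.
\item[(b)] Estimating $W_1$ with additive error $\kappa_0d$, for an absolute constant $\kappa_0>0$.
\item[(c)] Computing an $\alpha$-approximation of the Euclidean $p$-Wasserstein distance, for a fixed $\alpha<\sqrt3$ and any $p\ge1$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $W_1\le r$ in case (i) and $W_1\ge(1-\delta)(3-\delta)r$ in case (ii). Taking $\delta$ small proves (a). For $\delta=1/4$ the second bound exceeds $2r$, which proves (b). The Euclidean distance on the cube is $\sqrt\rho$. So the Euclidean $p$-Wasserstein distance is at most $\sqrt r$ in case (i) and at least $(1-\delta)\sqrt{(3-\delta)r}$ in case (ii). This proves (c).
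\end{proof}

The step from Proposition~\ref{prop:gap} to Theorem~\ref{thm:cube} is the following lemma. Its essential feature is that each point is replaced by a distribution. A related pair must be matched with all of its mass, although each player chooses a distribution without knowing the other's point.

\begin{lemma}[Encoding by couplings]\label{lem:encode}
For every $\delta\in(0,1)$ there is a constant $C_\delta$ with the following property. Let $E\subseteq\cA\times\cB$ have bilinear size at most $D$, where $D\ge1$. There are integers $D\le r\le d\le C_\delta D$ and probability measures $(\lambda_a)_{a\in\cA}$ and $(\lambda'_{a'})_{a'\in\cB}$ on $\{0,1\}^d$ such that:
\begin{enumerate}
\item[(i)] if $(a,a')\in E$, some coupling of $\lambda_a$ and $\lambda'_{a'}$ has $\rho=r$ almost surely;
\item[(ii)] if $(a,a')\notin E$, the supports of $\lambda_a$ and $\lambda'_{a'}$ are at distance at least $(3-2\delta)r$.
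\end{enumerate}
All these measures are empirical measures of multisets of one size, which is at most $2^{C_\delta D}$.
\end{lemma}

Lemma~\ref{lem:encode} and Theorem~\ref{thm:cube} are proved in Appendix~\ref{app:cube}.

\begin{remark}[Comparison with existing bounds]
For constant factors below $3$, Theorem~\ref{thm:cube} raises the bound of \cite{AIK} from $\Omega(d)$ to $2^{\Omega(\sqrt d)}$. To our knowledge, no bound superpolynomial in $d$ has appeared for interactive protocols at any constant accuracy. In terms of the number of points, our bound is $2^{\Omega(\sqrt{\log n})}$, which exceeds every power of $\log n$.
\end{remark}

\begin{remark}[What remains open]
We do not know whether the exponent $\sqrt d$ is optimal, and we have made no attempt to optimize the constants. We also prove nothing new for factors $\alpha\ge3$. The number $3$ is the limit of Lemma~\ref{lem:encode}: by the triangle inequality, the ends of a path of three related pairs are at $W_1$-distance at most $3r$. Rubinstein \cite{Rubinstein} discusses the same barrier for closest pair problems.
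\end{remark}

\section{Sublinear algorithms}\label{sec:application}

We now apply Section~\ref{sec:main} to algorithms that see only part of their input at a time. A \emph{$B$-bit oracle} for $\mu$ answers a query with a string of $B$ bits, whose law depends only on the query and on $\mu$. The query itself may be arbitrarily long. One example is the conditional sampling oracle of \cite{CRS,CFGM}, which returns a sample from $\mu$ conditioned on any given set. Another returns the exact mass of any given set. For multisets of a known size $n\le2^d$, both have $B\le d+1$.

\begin{corollary}[Oracles and streams]\label{cor:oracle}
Consider any one of the tasks in Corollary~\ref{cor:approx}.
\begin{enumerate}
\item[(a)] A randomized algorithm with $B$-bit oracles for $\mu$ and $\nu$ needs $2^{\Omega(\sqrt d)}/B$ adaptive queries. In particular, it needs $2^{\Omega(\sqrt d)}$ conditional samples, even if it may also query the masses of arbitrary sets.
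\item[(b)] A randomized streaming algorithm that makes $p$ passes with $S$ bits of memory must have $pS\ge2^{\Omega(\sqrt d)}$, even on insertion-only streams.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), both players run the algorithm using public randomness, so both know every query. The owner of the queried measure generates the answer and announces it. For (b), list Alice's points before Bob's. The players run the algorithm by exchanging its memory at most $2p$ times.
\end{proof}

A common way to make transport easier is to regularize it. For $\varepsilon>0$, the entropic cost is
\[
\OT_{c,\varepsilon}(\mu,\nu):=\min_{\pi\in\Pi(\mu,\nu)}
\Big\{\int c\,d\pi+\varepsilon\,\mathrm{KL}(\pi\,\|\,\mu\otimes\nu)\Big\},
\]
with natural logarithms in the relative entropy. For $c$ with values in $[0,1]$ and $\varepsilon\le1$, the plug-in estimate from $N$ independent samples of each measure has mean squared error at most $e^{C/\varepsilon}/N$, where $C$ is absolute. This is the two-marginal case of Theorem~4.1 of Li and Chen \cite{LC}, with the constant stated there; that case goes back to Rigollet and Stromme \cite{RS}. Regularization therefore reduces the dependence on the domain size to a logarithm. The next result shows that no protocol can combine this with a polynomial dependence on $1/\varepsilon$.

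\begin{corollary}[Entropic transport]\label{cor:entropic}
Let $\varepsilon>0$ be sufficiently small and let $n\ge e^{1/(4\varepsilon)}$. For every cost $c:[n]\times[n]\to[0,1]$, the value $\OT_{c,\varepsilon}$ can be estimated within $1/5$ using $e^{O(1/\varepsilon)}\log n$ bits. For some such cost, $2^{\Omega(1/\sqrt\varepsilon)}$ bits are necessary.
\end{corollary}

\begin{proof}
For the upper bound, Alice sends $\lceil75e^{C/\varepsilon}\rceil$ samples and Bob computes the plug-in estimate. Chebyshev's inequality bounds the error probability by $1/3$.

For the lower bound, apply Theorem~\ref{thm:cost} with $\delta=1/4$ on $n_0=\lfloor e^{1/(4\varepsilon)}\rfloor$ points, and extend the cost arbitrarily. Every coupling of measures on $n_0$ points satisfies $0\le\mathrm{KL}(\pi\,\|\,\mu\otimes\nu)\le\ln n_0$. Hence $\OT_{c,\varepsilon}\le1/4$ in one case and $\OT_{c,\varepsilon}\ge3/4$ in the other.
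\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ARW} A. Abboud, A. Rubinstein and R. Williams. Distributed PCP theorems for hardness of approximation in P. \emph{FOCS}, 2017.

\bibitem{ADIW} A. Andoni, K. Do Ba, P. Indyk and D. Woodruff. Efficient sketches for earth-mover distance, with applications. \emph{FOCS}, 2009.

\bibitem{AIK} A. Andoni, P. Indyk and R. Krauthgamer. Earth mover distance over high-dimensional spaces. \emph{SODA}, 343--352, 2008.

\bibitem{AKR} A. Andoni, R. Krauthgamer and I. Razenshteyn. Sketching and embedding are equivalent for norms. \emph{STOC}, 2015.

\bibitem{BB} A. Belovs and E. Blais. A polynomial lower bound for testing monotonicity. \emph{STOC}, 2016.

\bibitem{CRS} C. Canonne, D. Ron and R. Servedio. Testing probability distributions using conditional samples. \emph{SIAM J. Comput.} 44, 2015.

\bibitem{CFGM} S. Chakraborty, E. Fischer, Y. Goldhirsh and A. Matsliah. On the power of conditional samples in distribution testing. \emph{SIAM J. Comput.} 45, 2016.

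\bibitem{Charikar} M. Charikar. Similarity estimation techniques from rounding algorithms. \emph{STOC}, 2002.

\bibitem{CFKMP} A. Chattopadhyay, Y. Filmus, S. Koroth, O. Meir and T. Pitassi. Query-to-communication lifting using low-discrepancy gadgets. \emph{SIAM J. Comput.} 50, 2021. arXiv:1904.13056.

\bibitem{CC} H. Chen and R. Cramer. Algebraic geometric secret sharing schemes and secure multi-party computations over small fields. \emph{CRYPTO}, 2006.

\bibitem{CJLW} X. Chen, R. Jayaram, A. Levi and E. Waingarten. New streaming algorithms for high dimensional EMD and MST. \emph{STOC}, 2022. arXiv:2111.03528.

\bibitem{FLNRRS} E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld and A. Samorodnitsky. Monotonicity testing over general poset domains. \emph{STOC}, 2002.

\bibitem{GS} A. Garcia and H. Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. \emph{J. Number Theory} 61, 248--273, 1996.

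\bibitem{GORY} C. Gartland, M. Ostrovskii, Y. Rabani and R. Young. $L_1$-distortion of earth mover distances and transportation cost spaces on high dimensional grids. arXiv:2602.19434, 2026.

\bibitem{GPW} M. G\"o\"os, T. Pitassi and T. Watson. Query-to-communication lifting for BPP. \emph{FOCS}, 2017.

\bibitem{Indyk06} P. Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. \emph{J. ACM} 53, 2006.

\bibitem{KN} S. Khot and A. Naor. Nonembeddability theorems via Fourier analysis. \emph{Math. Ann.} 334, 2006.

\bibitem{KSKW} M. Kusner, Y. Sun, N. Kolkin and K. Weinberger. From word embeddings to document distances. \emph{ICML}, 2015.

\bibitem{LC} P. Li and X. Chen. Sample complexity and weak limits of nonsmooth multimarginal Schr\"odinger system with application to optimal transport barycenter. arXiv:2502.02726.

\bibitem{NW} N. Nisan and A. Wigderson. Hardness vs randomness. \emph{J. Comput. System Sci.} 49, 1994.

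\bibitem{PSW} A. Padaki, K. Singal and E. Waingarten. A near-optimal space lower bound for Euclidean diameter estimation in dynamic streams. arXiv:2609.19089, 2026.

\bibitem{PRW} R. K. S. Pallavoor, S. Raskhodnikova and E. Waingarten. Approximating the distance to monotonicity of Boolean functions. \emph{SODA}, 2020.

\bibitem{PR} M. Parnas and D. Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. \emph{Theoret. Comput. Sci.} 381, 2007.

\bibitem{RRV} R. Raz, O. Reingold and S. Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. \emph{J. Comput. System Sci.} 65, 2002.

\bibitem{RS} P. Rigollet and A. Stromme. On the sample complexity of entropic optimal transport. \emph{Ann. Statist.} 53, 2025.

\bibitem{Rohatgi} D. Rohatgi. Conditional hardness of earth mover distance. arXiv:1909.11068, 2019.

\bibitem{Rubinstein} A. Rubinstein. Hardness of approximate nearest neighbor search. \emph{STOC}, 2018. arXiv:1803.00904.

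\bibitem{RTG} Y. Rubner, C. Tomasi and L. Guibas. The earth mover's distance as a metric for image retrieval. \emph{Int. J. Comput. Vis.} 40, 2000.

\bibitem{Stichtenoth} H. Stichtenoth. \emph{Algebraic Function Fields and Codes}, 2nd ed. Springer, 2009.

\bibitem{Talagrand} M. Talagrand. How much are increasing sets positively correlated? \emph{Combinatorica} 16, 1996.

\end{thebibliography}

\newpage
\appendix
\begin{center}\textbf{\Large Appendix}\end{center}

\noindent The proofs are arranged in four parts.
\begin{itemize}
\item Appendix~\ref{app:geometry} proves the two lemmas on the incidence graph.
\item Appendix~\ref{app:query} proves the query lower bound.
\item Appendix~\ref{app:transport} converts it into a lower bound for transport with a zero--one cost.
\item Appendix~\ref{app:cube} encodes that cost in the Hamming cube.
\end{itemize}

\section{Properties of the incidence graph}\label{app:geometry}

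\begin{proof}[Proof of Lemma~\ref{lem:design}]
Draw $2K$ words independently and uniformly from $[s]^s$. Two of them agree in more than $s/2$ positions with probability at most $2^ss^{-s/2}$. The probability that this happens for some pair is at most
\[
2K^2\cdot2^ss^{-s/2}=2(8/\sqrt s)^s<\tfrac12 ,
\]
because $s\ge256$.

For each pair, $\bE\,2^{\agr}=(1+1/s)^s\le e$. By Markov's inequality, the sum of $2^{\agr}$ over all ordered pairs of different draws is at most $8eK^2$ with probability at least $1/2$.

Fix an outcome in which this sum is at most $8eK^2$ and all agreements are at most $s/2$. The words are then distinct. Fewer than $K$ of them have a row sum greater than $8eK$. Keep $K$ of the others, and note that $8e<22$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stars}]
Let $x$ be an active point on an active line $\ell$ in direction $i$. Every cell of $\cC(x)$ in a direction other than $i$ belongs to $\cC(\ell)$, and so is unmarked. Since $x$ is active, the unique marked cell of $\cC(x)$ is $(i,\varphi_i(x))$. In particular, $i\in J(T)$ and $i$ is determined by $x$. Thus $x$ lies on no other active line.

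It follows that $H[z(T)]$ consists of isolated vertices and disjoint stars centered at lines with directions in $J(T)$. Conversely, let $\ell$ be an active line in a direction $i\in J(T)$, and let $(i,y)\in T$. Then $\ell$ contains a point $x$ with $\varphi_i(x)=y$, and this point is active. So $\ell$ is the center of a star with at least one edge. The matching number is the number of these stars.
\end{proof}

\section{Lower bound for adaptive queries}\label{app:query}

\begin{proof}[Proof of Proposition~\ref{prop:query}]
We define two laws for $T$. Under both, the directions are independent.
\begin{itemize}
\item Under $\bP_1$, with probability $2\theta$ a direction receives one mark at a uniformly random cell.
\item Under $\bP_2$, with probability $\theta$ a direction receives marks at two independent uniformly random cells, which may coincide.
\end{itemize}
Otherwise the direction receives no mark.

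\medskip\noindent\textbf{Step 1: the two laws satisfy the promise.}
The size of $J(T)$ is binomial, with mean $2\theta K$ under $\bP_1$ and $\theta K$ under $\bP_2$. By Chebyshev's inequality, it differs from its mean by more than $\theta K/4$ with probability at most $32/(\theta K)<0.001$.

Lemma~\ref{lem:stars} gives $\mat(H[z(T)])\le|J(T)|M/K$. Hence $z(T)$ is a NO instance with $\bP_2$-probability at least $0.99$.

Let $Y$ be the number of inactive lines with direction in $J(T)$. The set $\cC(\ell)$ has no cell in the direction of $\ell$. So the activity of $\ell$ is independent of whether its direction lies in $J(T)$. Under $\bP_1$, each cell is marked with probability $2\theta/K$, and \eqref{eq:cells} yields
\[
\bE_1Y\le M\cdot2\theta\cdot22K\cdot\frac{2\theta}{K}=88\theta^2M .
\]
Therefore $\bP_1(Y>\theta M/4)\le352\theta<0.022$. By Lemma~\ref{lem:stars}, with $\bP_1$-probability at least $0.97$,
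\[
\mat(H[z(T)])=\frac{|J(T)|M}{K}-Y\ge\tfrac74\theta M-\tfrac14\theta M=\tfrac32\theta M .
\]

\medskip\noindent\textbf{Step 2: comparison of transcripts.}
Fix a deterministic decision tree of depth at most $Q$. When it queries $v$, we reveal the whole set $T\cap\cC(v)$, which determines $z_v(T)$. Call the resulting record the \emph{transcript}. It determines the output of the tree.

Let $\tau$ be a transcript with $\bP_1(\tau)>0$. Let $S$ be the union of the sets $\cC(v)$ queried in $\tau$, and let $T_0\subseteq S$ be the set of marks found. Since the tree is deterministic, $\tau$ occurs exactly when $T\cap S=T_0$. Let $\sigma_i$ be the fraction of the $K$ cells in direction $i$ that lie in $S$. By \eqref{eq:cells},
\[
\sigma_i\le Q/\sqrt K .
\]
The set $T_0$ has at most one cell in each direction, and the probability of $\tau$ is a product over directions under both laws.

If $i\notin J(T_0)$, its factor is $1-2\theta\sigma_i$ under $\bP_1$. Under $\bP_2$ it is
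\[
1-\theta+\theta(1-\sigma_i)^2\ge1-2\theta\sigma_i .
\]
If $i\in J(T_0)$, its factor is $2\theta/K$ under $\bP_1$. Under $\bP_2$ it is
\[
\theta\Big[\big(1-\sigma_i+\tfrac1K\big)^2-(1-\sigma_i)^2\Big]\ge\frac{2\theta}{K}(1-\sigma_i).
\]
Multiplying these inequalities gives
\[
\bP_2(\tau)\ge\bP_1(\tau)\prod_{i\in J(T_0)}(1-\sigma_i)
\ge\bP_1(\tau)\Big(1-\frac{Q\,|T_0|}{\sqrt K}\Big).
\]
The total variation distance between the two laws of the transcript is thus at most $Q\,\bE_1|T_0|/\sqrt K$.

\medskip\noindent\textbf{Step 3: few marks are found.}
Work under $\bP_1$ and condition on the history before a query. Consider a cell that has not yet been revealed. If a mark has been found in its direction, the cell is unmarked. Otherwise, let $\sigma$ be the fraction of that direction revealed so far. The cell is then marked with conditional probability
\[
\frac{2\theta/K}{1-2\theta\sigma}\le\frac{4\theta}{K}.
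\]
A query reveals at most $22K$ cells, so $\bE_1|T_0|\le88\theta Q\le Q$. The total variation distance in Step~2 is therefore at most $Q^2/\sqrt K$.

\medskip\noindent\textbf{Step 4: conclusion.}
Suppose that a randomized tree of depth $Q$ solves $F_s$ with error at most $0.35$. By Step~1, it answers YES with probability at least $0.65\cdot0.97>0.63$ under $\bP_1$ and at most $0.36$ under $\bP_2$. Averaging the bound of Step~3 over its random choices gives $Q^2/\sqrt K\ge1/4$.
\end{proof}

\section{From queries to transport}\label{app:transport}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Put $b:=\lceil C_0\log(2M)\rceil=\Theta(s^2)$. For large $s$ we have $\frac13+2^{-b/16}\le0.35$. Theorem~\ref{thm:lifting} and Proposition~\ref{prop:query} then give
\begin{equation}\label{eq:lifted}
R^{\rm cc}(F_s\circ\mathrm{IP}_b)\ge2^{s/4}\qquad\text{for all }s\ge s_0 .
\end{equation}
We reduce this problem to transport without any communication.

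\medskip\noindent\textbf{Step 1: a public relation.}
Put $\Delta:=M-\frac32\theta M$, which is an integer, and let $\Delta_\bot:=[\Delta]\times\{\bot\}$. Define
\begin{align*}
\cA_0&:=\big(X\times\F_2^b\times\{0,1\}\big)\sqcup\big(L\times\F_2^b\times\{*\}\big)\sqcup\Delta_\bot,\\
\cB_0&:=\big(L\times\F_2^b\times\{0,1\}\big)\sqcup\big(X\times\F_2^b\times\{*\}\big)\sqcup\Delta_\bot.
\end{align*}
The last entry of an element is its \emph{type}. The relation $E_0\subseteq\cA_0\times\cB_0$ consists of exactly the following pairs.
\begin{enumerate}
\item[(E1)] An element $(v,u,\sigma)$ with $\sigma\in\{0,1\}$ on either side is related to $(v',w,*)$ on the other side if $v=v'$ and $\langle u,w\rangle=\sigma$.
\item[(E2)] $(x,u,0)\in\cA_0$ is related to $(\ell,w,0)\in\cB_0$ if $x\in\ell$.
\item[(E3)] An element of type $\bot$ is related to every element of the other side.
\end{enumerate}
Both $\cA_0$ and $\cB_0$ have size $2^{O(s^2)}$.

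We claim that $E_0$ has bilinear size $O(s^2)$. First fix a pair of types.
\begin{itemize}
\item For (E1), name the elements of $X$, and those of $L$, by strings of $s^2$ bits. The condition $v=v'$ consists of the equations $v_j\cdot1+1\cdot v'_j=0$. The equation $\langle u,w\rangle+\sigma\cdot1=0$ uses $b+1$ further products.
\item For (E2), let $\ell$ have direction $i$. Let $m$ be the indicator matrix of the complement of $U_i$, and let $y$ be the common value of $m\odot x'$ for $x'\in\ell$. Then $x\in\ell$ if and only if $x_j\cdot m_j+1\cdot y_j=0$ for all $s^2$ entries $j$.
\item A full relation needs no equation. An empty relation is defined by $1\cdot1=0$.
\end{itemize}
Now extend the two maps for each pair of types by zero outside their respective types. The equations for that pair then hold automatically for elements of any other pair of types. Concatenating the $16$ systems proves the claim.

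\medskip\noindent\textbf{Step 2: the players' sets.}
Given her input $(u_v)$, Alice forms the set $A\subseteq\cA_0$ consisting of $\Delta_\bot$ and all elements of the form $(v,u_v,\sigma)$. Bob forms $B\subseteq\cB_0$ from $(w_v)$ in the same way. Both sets have size
\[
N:=3M+\Delta\le4M .
\]
Let $G$ be the bipartite graph induced by $E_0$ on $A\sqcup B$. Let $G'$ be obtained from $G$ by deleting the elements of type $\bot$. Write $z_v=\langle u_v,w_v\rangle$.

For each $v\in V$, the element of type $*$ named $v$ has exactly one neighbor in $G'$, namely the element of type $z_v$ named $v$. These $2M$ edges are disjoint. Each has an endpoint of degree one, so some maximum matching contains all of them. Delete their endpoints. What remains are the type-$0$ elements with $z_v=1$, which span a copy of $H[z]$, and the type-$1$ elements with $z_v=0$, which are isolated. Hence
\[
\mat(G')=2M+\mat(H[z]).
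\]

In a YES instance, $\mat(G')\ge2M+\frac32\theta M=N-2\Delta$. Take a matching of exactly this size in $G'$. It leaves $\Delta$ vertices of $G'$ unmatched on each side, and these can be matched to the elements of type $\bot$. So $G$ has a perfect matching.

In a NO instance,
\[
\mat(G)\le\mat(G')+2\Delta\le N-\tfrac14\theta M\le(1-\gamma)N,\qquad\gamma:=\theta/16 .
\]

\medskip\noindent\textbf{Step 3: amplification.}
Put $t:=\lceil2\gamma^{-2}\ln(2/\delta)\rceil$, $\cA:=\cA_0^t$ and $\cB:=\cB_0^t$. Let $E$ consist of the pairs of tuples that are related by $E_0$ in every coordinate. Concatenation shows that $E$ has bilinear size $O(ts^2)$, and $\cA,\cB$ have size $2^{O(ts^2)}$. These are the required bounds if $C_1$ is large enough.

Let $\mu$ and $\nu$ be uniform on $A^t$ and $B^t$, which both have size $N^t$. In a YES instance, applying the perfect matching in every coordinate gives $\OT_E(\mu,\nu)=0$.

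In a NO instance, K\H{o}nig's theorem provides a vertex cover $A'\sqcup B'$ of $G$ with $|A'|+|B'|\le(1-\gamma)N$. If $(a,a')\in E\cap(A^t\times B^t)$, then
\[
\sum_{j=1}^t\mathbf 1_{A'}(a_j)+\sum_{j=1}^t\mathbf 1_{B'}(a'_j)\ge t .
\]
The means of these two sums under $\mu$ and $\nu$ add up to at most $(1-\gamma)t$. So one of the sums exceeds its mean by at least $\gamma t/2$. Each of these two events depends on only one marginal, and has probability at most $e^{-\gamma^2t/2}$ by Hoeffding's inequality. Every coupling $\pi$ therefore satisfies
\[
\pi(E)\le2e^{-\gamma^2t/2}\le\delta ,
\]
that is, $\OT_E(\mu,\nu)\ge1-\delta$.

A protocol for the transport problem thus solves $F_s\circ\mathrm{IP}_b$, and \eqref{eq:lifted} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
Apply Proposition~\ref{prop:gap} with
\[
s=\Big\lfloor\sqrt{\log n/(2C_1\log(2/\delta))}\Big\rfloor .
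\]
For large $n$ we have $s\ge s_0$ and $2^D\le n$. Identify $\cA$ and $\cB$ with subsets of $[n]$, and take $c=1-\mathbf 1_E$.
\end{proof}

\section{Encoding in the Hamming cube}\label{app:cube}

We begin with an encoding of a single bipartite graph. It will be applied to a graph of constant size.

\begin{lemma}[Cosets of the cycle space]\label{lem:cosets}
Let $\Gamma$ be a connected bipartite graph with edge set $E(\Gamma)$. There are probability measures $\omega_p$ on $\{0,1\}^{E(\Gamma)}$, one for each vertex $p$, that are uniform on sets of one size and have the following properties.
\begin{enumerate}
\item[(i)] If $p$ and $p'$ are adjacent, some coupling of $\omega_p$ and $\omega_{p'}$ has Hamming distance $1$ almost surely.
\item[(ii)] If $p$ and $p'$ lie on opposite sides and are not adjacent, the supports of $\omega_p$ and $\omega_{p'}$ are at distance at least $3$.
\end{enumerate}
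\end{lemma}

\begin{proof}
Let $\partial:\F_2^{E(\Gamma)}\to\F_2^{V(\Gamma)}$ be the linear map that sends an edge to the sum of its endpoints. Fix a vertex $o$, and let $\omega_p$ be uniform on $\partial^{-1}(\mathbf 1_p+\mathbf 1_o)$. Since $\Gamma$ is connected, this set is nonempty, and so it is a coset of $\ker\partial$.

If $p$ and $p'$ are joined by an edge, flipping the coordinate of that edge maps $\omega_p$ to $\omega_{p'}$. This proves (i).

For (ii), take $\xi$ and $\xi'$ in the two supports. The edge set $\xi+\xi'$ has odd degree exactly at $p$ and $p'$, so it contains a path between them. This path has odd length and is not a single edge. Hence $\xi+\xi'$ has at least three edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:encode}]
Let $f,h,\Lambda$ represent $E$, using exactly $D$ coordinates.

\medskip\noindent\textbf{Step 1: choice of the code.}
Let $k$ be the least power of $2$ with $k\ge3+6/\delta$, and put $q:=k^2$. Let $D'$ be the least of the numbers $k,k^2,k^3,\dots$ that is at least $D$. Then $D\le D'\le kD$. Put
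\[
r:=(k-3)D',\qquad\text{so that}\qquad 6D'\le\delta r .
\]
Theorem~\ref{thm:GS} gives a function field over $\F_q$ of genus $g\le D'$ with at least $(k-1)D'\ge1+D+r$ rational places. Choose distinct rational places
\[
P_\infty,\quad P_1,\dots,P_D,\quad R_1,\dots,R_r ,
\]
and write $\mathrm{ev}(\phi):=(\phi(P_1),\dots,\phi(P_D))$.

We regard $\F_2$ as a subfield of $\F_q$. Since $3D'\ge D+2g-1$, fact (F3) lets us fix functions $\phi_a,\psi_{a'}\in\cL_{3D'}$ with
\[
\mathrm{ev}(\phi_a)=f(a),\qquad\mathrm{ev}(\psi_{a'})=h(a').
\]
Consider the linear space
\[
\cZ:=\{\zeta\in\cL_{6D'}:\Lambda\,\mathrm{ev}(\zeta)=0\}.
\]
By (F1), $\phi_a\psi_{a'}\in\cL_{6D'}$. Moreover, $\mathrm{ev}(\phi_a\psi_{a'})=f(a)\odot h(a')$. Consequently
\begin{equation}\label{eq:product}
(a,a')\in E\iff\phi_a\psi_{a'}\in\cZ .
\end{equation}

\medskip\noindent\textbf{Step 2: the measures.}
Let $\Gamma$ be the bipartite graph on two copies of $\F_q^2$ in which a left vertex $(x,y)$ is adjacent to a right vertex $(x',y')$ if $xx'+y=y'$. It has $q^3$ edges. It is also connected. Indeed, left vertices with different first coordinates have a common neighbor, left vertices with the same first coordinate are linked through any left vertex with a different one, and every right vertex has a neighbor. Let $(\omega_p)$ be the measures given by Lemma~\ref{lem:cosets}, and put $d:=q^3r$.

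To sample from $\lambda_a$, choose $\zeta$ uniformly from $\cZ$ and form the left vertices
\[
p_j:=\big(\phi_a(R_j),\zeta(R_j)\big),\qquad j\in[r].
\]
Then concatenate independent samples from $\omega_{p_1},\dots,\omega_{p_r}$. To sample from $\lambda'_{a'}$, choose $\zeta'$ uniformly from $\cZ$ and do the same with the right vertices
\[
p'_j:=\big(\psi_{a'}(R_j),\zeta'(R_j)\big),\qquad j\in[r].
\]
By the definition of $\Gamma$,
\begin{equation}\label{eq:local}
p_j\text{ is adjacent to }p'_j\iff(\phi_a\psi_{a'}+\zeta-\zeta')(R_j)=0 .
\end{equation}

All these measures are empirical measures of multisets of the same size $|\cZ|\,|\ker\partial|^r$, which is at most $q^{6D'+1}2^{d}$. Since $k$ depends only on $\delta$, the stated bounds on $r$, $d$ and this size hold for a suitable $C_\delta$.

\medskip\noindent\textbf{Step 3: related pairs.}
Suppose that $(a,a')\in E$. Choose $\zeta$ uniformly from $\cZ$ and set $\zeta':=\phi_a\psi_{a'}+\zeta$. By \eqref{eq:product}, $\zeta'$ is also uniform on $\cZ$. By \eqref{eq:local}, $p_j$ and $p'_j$ are adjacent for every $j$. Given $\zeta$, couple the $r$ blocks independently using Lemma~\ref{lem:cosets}(i). This is a coupling of $\lambda_a$ and $\lambda'_{a'}$ with distance exactly $r$.

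\medskip\noindent\textbf{Step 4: unrelated pairs.}
Suppose that $(a,a')\notin E$, and let $\zeta,\zeta'\in\cZ$ be arbitrary. By \eqref{eq:product}, the function $\phi_a\psi_{a'}+\zeta-\zeta'$ lies outside $\cZ$. It is therefore a nonzero element of $\cL_{6D'}$. By (F2), it vanishes at no more than $6D'\le\delta r$ of the places $R_j$.

A block with $p_j$ and $p'_j$ not adjacent contributes at least $3$ to the distance, by Lemma~\ref{lem:cosets}(ii). Every other block contributes at least $1$, because $\omega_{p_j}$ and $\omega_{p'_j}$ are supported on different cosets. The total distance is at least $3r-2\delta r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Apply Proposition~\ref{prop:gap} and then Lemma~\ref{lem:encode}, both with $\delta/2$ in place of $\delta$. Given an instance $(\mu_0,\nu_0)$ from the proposition, the players form
\[
\mu:=\sum_a\mu_0(a)\,\lambda_a,\qquad\nu:=\sum_{a'}\nu_0(a')\,\lambda'_{a'} .
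\]
This needs no communication.

If $\OT_E(\mu_0,\nu_0)=0$, draw $(a,a')$ from a coupling supported on $E$, and then use Lemma~\ref{lem:encode}(i). This gives case (i) of the theorem.

Suppose instead that $\OT_E(\mu_0,\nu_0)\ge1-\delta/2$, and let $(\xi,\xi')$ be any coupling of $\mu$ and $\nu$. Given $(\xi,\xi')$, draw $a$ and $a'$ independently, with probabilities
\[
\frac{\mu_0(a)\lambda_a(\xi)}{\mu(\xi)}
\qquad\text{and}\qquad
\frac{\nu_0(a')\lambda'_{a'}(\xi')}{\nu(\xi')} .
\]
Then $(a,a')$ is a coupling of $\mu_0$ and $\nu_0$, so it lies outside $E$ with probability at least $1-\delta/2$. Almost surely, $\xi$ and $\xi'$ lie in the supports of $\lambda_a$ and $\lambda'_{a'}$. Lemma~\ref{lem:encode}(ii) now gives case (ii) of the theorem. Distinguishing the two cases therefore requires at least $2^{s/4}$ bits.

It remains to choose $s$. The measures $\mu$ and $\nu$ are empirical measures of multisets of one size $n$. There is a constant $C=C(\delta)$ such that both $\log n$ and the dimension of the cube used above are at most $Cs^2$. Also $r\ge D\ge s^2$. For a given large $d$, take $s=\lfloor\sqrt{d/C}\rfloor$ and pad all points with zeros to length $d$. Then
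\[
n\le2^d,\qquad r\ge\frac{d}{4C},\qquad 2^{s/4}\ge2^{\sqrt{d/C}/8},
\]
which proves the theorem.
\end{proof}

\end{document}
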